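# Absolute integral closures detect regularity in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(R,\mathfrak m,k)$ be a Noetherian local domain with absolute integral closure $R^+$. We prove that $R$ is regular if $\operatorname{Tor}_i^R(R^+,k)=0$ for a single $i\ge1$. This answers a question of Bhatt, Iyengar and Ma, with no restriction on the characteristic and no excellence hypothesis. We also answer a question of André and Fiorot: a Noetherian ring is regular if and only if all its finite coverings are fpqc coverings. Finally, over a normal local domain containing $\mathbb Q$, we show that every finitely generated reflexive module is a direct summand of a finite sum of copies of $R^+$.

## 1. Introduction

All rings are commutative. For a domain $R$, let $R^+$ be its integral closure in an algebraic closure of its fraction field. Kunz's theorem characterizes regularity in prime characteristic by flatness of Frobenius. The following two questions ask for analogues that are valid in characteristic zero.

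**Question 1** (Bhatt–Iyengar–Ma [BIM, end of §4]). Let $(R,\mathfrak m,k)$ be a Noetherian local domain of characteristic $0$. If $\operatorname{Tor}^R_i(R^+,k)=0$ for some $i\ge1$, is $R$ regular?

A *finite covering* is a finite surjective morphism $\operatorname{Spec}S\to\operatorname{Spec}R$. It is an *fpqc covering* if some $S$-algebra is faithfully flat over $R$.

**Question 2** (André–Fiorot [AF]). For which Noetherian rings is every finite covering an fpqc covering?

### Previous results

The implication in Question 1 was known for excellent domains in these cases:

- prime characteristic, by Aberbach–Li [AL] (see also [BIM, Theorem 4.13]);
- mixed characteristic, by [BIM] in dimension at most three and by Bhatt [Bh, Remark 5.6] in general.

In equal characteristic zero, Patankar [Pa] proved it for finitely generated graded rings of dimension two, and Tavanfar [Ta, Corollary 4.2] treated complete local domains of dimension two. In August 2026, Asgharzadeh and Patankar [AP] proved the toric case and recorded the general case as open.

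The paper [AP] also records two problems of Asgharzadeh and Mahdavi. They ask whether $\operatorname{Ext}^i_R(k,A)=0$ for some $i>\dim R$ forces regularity, when $A=R^+$ in equal characteristic zero and when $A$ is perfectoid. The first was known for normal toric rings [AP]. The second was known in prime characteristic [As] and for isolated singularities [AP].

For Question 2, André and Fiorot proved that regular rings have the property, using big Cohen–Macaulay algebras. They obtained a converse in prime characteristic from Kunz's theorem. Partial results in characteristic zero are in [Pa, §6].

### New results

**Theorem A.** *Let $(R,\mathfrak m,k)$ be a Noetherian local ring that is not regular. Let $A$ be an $R$-algebra such that either*

*(a) $A$ is reduced and every element of $A$ is a square, or*

*(b) $A$ is perfectoid, in the sense of [BIM, Definition 3.5].*

*Let $U$ be any $A$-module. If $\operatorname{Tor}_j^R(U,k)\neq0$, then $\operatorname{Tor}_i^R(U,k)\ne0$ for all $i\ge j$. If $\operatorname{Ext}^j_R(k,U)\ne0$, then $\operatorname{Ext}^i_R(k,U)\ne0$ for all $i\ge j$.*

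**Corollary B.** *Let $(R,\mathfrak m,k)$ be a Noetherian local ring, and let $A$ be an $R$-algebra satisfying (a) or (b) with $\mathfrak mA\ne A$. For example, $R$ may be any Noetherian local domain and $A=R^+$. If $\operatorname{Tor}^R_i(A,k)=0$ for some $i\ge1$, or $\operatorname{Ext}^i_R(k,A)=0$ for some $i\ge\dim R$, then $R$ is regular.*

This answers Question 1 and both Ext problems. It removes excellence from the known results in prime and mixed characteristic. For perfectoid $A$, the Tor statement was proved in [BIM, Corollary 4.8] when $i\ge\dim R$, and the need for that bound was left open there.

**Theorem C.** *A Noetherian ring is regular if and only if every finite covering of its spectrum is an fpqc covering.*

In equal characteristic zero, an independent argument lets us replace $k$ by other modules.

**Theorem D.** *Let $R$ be a semilocal Noetherian normal domain containing $\mathbb Q$.*

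1. *Every finitely generated reflexive $R$-module is a direct summand of $(R^+)^n$ for some $n$.*
2. *For every $R$-module $M$ and every $i\ge1$, one has $\operatorname{Tor}_i^R(M,R^+)=0$ if and only if $M$ has flat dimension at most $i+1$.*

Thus, for any Noetherian local domain $R\supseteq\mathbb Q$ and any $i\geq 1$,
$$\operatorname{Tor}^R_i(R^+,k)=0\iff R\text{ is regular and }\dim R\le i+1 .$$

### Method

Put $J=\sqrt{\mathfrak mR^+}$. The method of [BIM] requires $R^+/J$ to have finite flat dimension over $R^+$. In equal characteristic zero, that dimension is the subject of a question of Aberbach and Hochster [AH, Question 3.7], which we do not settle.

We use instead the idea underlying Asgharzadeh and Tousi's treatment of non-Noetherian Cohen–Macaulay rings [AT], which builds on Hochster's theory of grade. One studies an infinitely generated ideal through the Koszul complexes of its finitely generated subideals. These complexes have finite length whatever the flat dimension of the quotient. We show that a Koszul relation witnessing the singularity of $R$ becomes a boundary in one of them, and that this is enough. Theorem D uses the other transfer device of [AT], the Reynolds operator.

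Using divided powers to obstruct finite flat dimension goes back to Gulliksen [GL, 1.4.9] and Avramov. Alvite, Barral and Majadas [ABM1, ABM2] developed this approach and proved descent of regularity from certain non-Noetherian rings. The additional ingredients here are Lemma 2.2, which makes the approach apply to $R^+$, and the truncation argument of §3, which handles arbitrary modules and a single vanishing Tor.

## 2. Killing a Koszul relation

In §§2–3, $(R,\mathfrak m,k)$ is a Noetherian local ring that is not regular, and $x=x_1,\dots,x_e$ minimally generates $\mathfrak m$. Write $\operatorname{Kos}(x;R)$ for the Koszul complex, with degree-one basis $T_1,\dots,T_e$ and $\partial T_l=x_l$.

Since $x$ is not a regular sequence, $H_1(\operatorname{Kos}(x;R))\ne0$. Fix a cycle
$$z=a_1T_1+\dots+a_eT_e$$
that is not a boundary. Then $\sum a_lx_l=0$, and minimality of $x$ gives $a_l\in\mathfrak m$.

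**Definition.** An $R$-algebra $A$ *kills $z$* if there is a finite sequence $y$ in $\sqrt{\mathfrak mA}$ such that the image of $z$ in $\operatorname{Kos}(x,y;A)$ is a boundary.

**Lemma 2.1.** *Let $A$ be an $R$-algebra and $J=\sqrt{\mathfrak mA}$. If multiplication $J\otimes_AJ\to A$ is injective, then $A$ kills $z$.*

*Proof.* Let $E$ be the Koszul complex over $A$ with degree-one basis consisting of $T_1,\dots,T_e$ and one element $Y_b$ for each $b\in J$, where $\partial Y_b=b$. Define
$$\beta:J\times J\to E_1/\partial E_2,\qquad \beta(a,b)=[aY_b].$$
This map is $A$-linear in $a$. It is symmetric because $\partial(Y_aY_b)=aY_b-bY_a$. Hence it is bilinear and factors through $J\otimes_AJ$.

Since $\partial(Y_{a_l}T_l)=a_lT_l-x_lY_{a_l}$, we have $[z]=\sum\beta(x_l,a_l)$. The tensor $\sum x_l\otimes a_l$ vanishes by hypothesis. So $z=\partial w$ for some $w\in E_2$, and $w$ involves only finitely many of the $Y_b$. ∎

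**Lemma 2.2.** *Let $A$ be a reduced ring in which every element is a square, and let $J$ be a radical ideal. Then $J\otimes_AJ\to A$ is injective.*

*Proof.* Given $a,b\in J$, write $a=\alpha^2$ and $b=\beta^2$. Then $\alpha,\beta\in J$, and
$$a\otimes b=\alpha\beta\,(\alpha\otimes\beta)=\alpha\beta\otimes\alpha\beta .$$
Thus $a\otimes b=b\otimes a$, and every pure tensor has the form $f\otimes f$ with $f\in J$. Choose $\iota\in A$ with $\iota^2=-1$. By the symmetry just proved,
$$f\otimes f+g\otimes g=(f+\iota g)\otimes(f-\iota g).$$
So a sum of two pure tensors is pure. By induction, every element of $J\otimes_AJ$ has the form $f\otimes f$. If its image $f^2$ is zero, then $f=0$. ∎

**Lemma 2.3.** *Let $A$ be perfectoid for the prime $p$, and let $J$ be a radical ideal containing $p$. Then $J\otimes_AJ\to A$ is injective.*

*Proof.* We use two known facts.

- The ideal $I=\sqrt{pA}$ is flat and idempotent, and $\bar A=A/I$ is perfect [BIM, Lemma 3.7 and its proof].
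- Two perfect algebras over a perfect ring are Tor-independent [BS, Lemma 3.16].

Since $I=I^2\subseteq IJ$, we have $I\otimes_AA/J=0$. As $I$ is flat, $\bar A\otimes^{\mathbf L}_AA/J\simeq A/J$. The ring $A/J$ is a reduced quotient of $\bar A$, so it is perfect. Therefore
$$\ker(J\otimes_AJ\to A)\cong\operatorname{Tor}_2^A(A/J,A/J)\cong\operatorname{Tor}_2^{\bar A}(A/J,A/J)=0.\qquad∎$$

A nonzero perfectoid $R$-algebra is $p$-adically complete, which forces $p\in\mathfrak m$. Hence **every algebra in Theorem A kills $z$**.

## 3. Algebras that kill $z$ allow no gaps in Tor

**Theorem 3.1.** *Suppose $A$ kills $z$, and let $U$ be an $A$-module. If $\operatorname{Tor}^R_j(U,k)\ne0$, then $\operatorname{Tor}^R_i(U,k)\ne0$ for all $i>j$.*

Fix $y=y_1,\dots,y_c$ as in the definition. Put
$$E=\operatorname{Kos}(x,y;A),\qquad \mathfrak b=(x,y)A,$$
and choose $w\in E_2$ with $\partial w=z$. Since $y$ is finite, some power of $\mathfrak b$ lies in $\mathfrak mA$.

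Complexes are graded homologically. The truncation $\tau_{\le n}V$ is the quotient of $V$ with terms $V_q$ for $q<n$, with $V_n/\partial V_{n+1}$ in degree $n$, and zero above.

### Cycles in every even degree

We use the theorem of Gulliksen and Schoeller [Av, Construction 6.3.1 and Theorem 6.3.5]. Starting from $\operatorname{Kos}(x;R)$, adjoin divided-power and exterior variables, degree by degree, to kill minimal generating sets of homology. The resulting DG algebra $F$ is a free resolution of $k$, its monomials form an $R$-basis, and $\partial F\subseteq\mathfrak mF$.

The class of $z$ is part of a basis of the $k$-vector space $H_1(\operatorname{Kos}(x;R))$. So we may assume that $F$ has a degree-two variable $X$ whose divided powers satisfy $\partial X^{(n)}=zX^{(n-1)}$. Set
$$D=\operatorname{Kos}(y;A)\otimes_RF .$$
This is a nonnegatively graded complex of free $A$-modules with a monomial basis. It contains $E$ as a DG subalgebra, and $\partial D\subseteq\mathfrak bD$.

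**Lemma 3.2.** *For every $n\geq0$ there is a cycle $\zeta_n\in D_{2n}$ in which the basis element $X^{(n)}$ has coefficient $1$.*

*Proof.* Write $w=\sum_\alpha w_\alpha$, where each $w_\alpha$ is a scalar times a product of two basis elements of $E_1$. The $w_\alpha$ are central, and $w_\alpha\,\partial w_\alpha=0$. Let $\sigma_q$ be the $q$-th elementary symmetric polynomial in the $w_\alpha$, with $\sigma_0=1$. For $q\geq1$,
$$\partial\sigma_q=\sum_\alpha(\partial w_\alpha)\,\sigma_{q-1}(w_\beta:\beta\ne\alpha)=\sum_\alpha(\partial w_\alpha)\,\sigma_{q-1}=z\sigma_{q-1}.$$
Put $\zeta_n=\sum_{q=0}^n(-1)^q\sigma_qX^{(n-q)}$. Then
$$\partial\zeta_n=\sum_{q=1}^n(-1)^qz\sigma_{q-1}X^{(n-q)}+\sum_{q=0}^{n-1}(-1)^qz\sigma_qX^{(n-q-1)}=0.\qquad∎$$

**Lemma 3.3.** *Let $V$ be a complex of $A$-modules with $H_q(V)=0$ for $q<s$. Let $u\in V_s$ be a cycle whose class is not in $\mathfrak bH_s(V)$. Then $\zeta_n\otimes u$ is nonzero in $H_{2n+s}(D\otimes_AV)$ for every $n$.*

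*Proof.* Put $W=H_s(V)/\mathfrak bH_s(V)$. In the derived category of $A$ there is a morphism
$$V\to\tau_{\le s}V\simeq H_s(V)[s]\to W[s]$$
that takes $[u]$ to an element $\bar u\ne0$. The functor $D\otimes_A-$ preserves quasi-isomorphisms, and the induced map takes $[\zeta_n\otimes u]$ to $[\zeta_n\otimes\bar u]$. The complex $D\otimes_AW$ has zero differential, and the coefficient of $X^{(n)}$ in $\zeta_n\otimes\bar u$ is $\bar u$. ∎

### What one vanishing Tor gives

A tower of modules $(H^t)_{t\ge1}$ is *pro-zero* if for each $t$ some transition map $H^{t'}\to H^t$ is zero. Pro-zero towers are closed under subobjects, quotients and extensions.

For $q>0$, the tower $\operatorname{Tor}_q^R(R/\mathfrak m^t,k)=H_q(F/\mathfrak m^tF)$ is pro-zero. Indeed, Artin–Rees gives an integer $a$ such that, for $f\in F_q$, the condition $\partial f\in\mathfrak m^{t+a}F_{q-1}$ implies $\partial f\in\mathfrak m^t\partial F_q$. Then $f\in\mathfrak m^tF_q+\partial F_{q+1}$.

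Choose free resolutions $G^t$ of $R/\mathfrak m^t$ with $G^t_0=R$, and chain maps $G^{t+1}\to G^t$ that are the identity in degree zero. For an $A$-module $U$ and $i\ge1$, set
$$V^t=\tau_{\le i-1}(U\otimes_RG^t).$$
This is a tower of complexes of $A$-modules, with compatible maps $U\to V^t$.

**Lemma 3.4.** *If $\operatorname{Tor}_i^R(U,k)=0$, then the tower $H_q(V^t\otimes_RF)$ is pro-zero for every $q\ge i$.*

*Proof.* The assertion concerns only the underlying $R$-modules. Let $P\to U$ be an $R$-free resolution, and put $Q=\tau_{\le i-1}P$. The quasi-isomorphisms
$$U\otimes_RG^t\longleftarrow P\otimes_RG^t\longrightarrow P/\mathfrak m^tP$$
are compatible with the transition maps. After truncating, we may therefore replace $V^t$ by $Q/\mathfrak m^tQ$.

Every term $N$ of $Q$ satisfies $\operatorname{Tor}_1^R(N,k)=0$. For the top term this module is $\operatorname{Tor}_i^R(U,k)$, and the other terms are free. Now $\operatorname{Tor}_1^{R/\mathfrak m^t}(N/\mathfrak m^tN,k)$ is a quotient of $\operatorname{Tor}_1^R(N,k)$. So $N/\mathfrak m^tN$ is flat over the Artinian ring $R/\mathfrak m^t$. Hence, naturally in $t$,
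$$H_q\big((N/\mathfrak m^tN)\otimes_RF\big)\cong N\otimes_RH_q(F/\mathfrak m^tF),$$
and this tower is pro-zero for $q>0$. Since $Q$ is concentrated in degrees $0,\dots,i-1$, filtering it by its terms proves the lemma. ∎

### Proof of Theorem 3.1

Suppose that $\operatorname{Tor}_j^R(U,k)\ne0$ and $\operatorname{Tor}_i^R(U,k)=0$ with $i>j$. Form the tower $V^t$ for this $i$, and put $L=\operatorname{Kos}(x;R)$.

The complex $L\otimes_Rk$ has zero differential. So $U\otimes^{\mathbf L}_Rk$ is a direct summand of $(L\otimes_RU)\otimes^{\mathbf L}_Rk$. It follows that $L\otimes_RU$ has nonzero homology in some degree at most $j$. Let $s$ be the least such degree, so that $s<i$, and put $H=H_s(L\otimes_RU)$.

The $A$-module $H$ is nonzero. It is killed by $\mathfrak m$, hence by a power of $\mathfrak b$. Thus $H\ne\mathfrak bH$. Choose a cycle $u\in L_s\otimes_RU$ whose class lies outside $\mathfrak bH$.

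Both maps
$$L\otimes_RU\longrightarrow L\otimes_RU\otimes_RG^1\longrightarrow L\otimes_RV^1$$
are isomorphisms on homology in degrees at most $s$. For the first, $G^1$ resolves $k$, so the middle complex has no homology below degree $s$ and has $H\otimes_Rk=H$ in degree $s$. The second is surjective, and its kernel has homology only in degrees at least $i>s$.

By Lemma 3.3, $\zeta_n\otimes u$ has nonzero image in the term $t=1$ of the tower
$$H_{2n+s}\big(D\otimes_A(L\otimes_RV^t)\big).$$
This class lifts to every term of the tower, because $u$ comes from $L\otimes_RU$. So the tower is not pro-zero, for any $n$.

On the other hand,
$$D\otimes_A(L\otimes_RV^t)\cong E\otimes_A(V^t\otimes_RF),$$
and $E$ is a complex of finite free modules in degrees $0,\dots,e+c$. Filter $E$ by its terms and apply Lemma 3.4. The tower is then pro-zero whenever $2n+s\ge i+e+c$, a contradiction. ∎

## 4. Proofs of Theorem A, Corollary B and Theorem C

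**Proof of Theorem A.** By §2, $A$ kills $z$, so Theorem 3.1 gives the Tor statement. Let $(-)^\vee$ be the Matlis duality functor over $R$, which is exact and faithful. Then $U^\vee$ is an $A$-module, and
$$\operatorname{Ext}^q_R(k,U)^\vee\cong\operatorname{Tor}^R_q(U^\vee,k).$$
The Ext statement follows from the Tor statement for $U^\vee$. ∎

**Proof of Corollary B.** Suppose $R$ is not regular. Since $\operatorname{Tor}^R_0(A,k)=A/\mathfrak mA\ne0$, Theorem A gives $\operatorname{Tor}^R_i(A,k)\ne0$ for all $i\ge0$.

For any $R$-module $C\ne\mathfrak mC$, there is $j\le\dim R$ with $\operatorname{Ext}^j_R(k,C)\ne0$. This is Foxby's bound on grade; see [AT, Corollary 2.5]. Taking $C=A$, Theorem A gives $\operatorname{Ext}^i_R(k,A)\ne0$ for all $i\ge\dim R$.

Finally, $R^+$ satisfies (a), and $\mathfrak mR^+\ne R^+$ by lying over. ∎

**Proof of Theorem C.** Finite coverings of regular Noetherian schemes are fpqc coverings by [AF].

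Conversely, suppose $R_{\mathfrak q}$ is not regular for some prime $\mathfrak q$. Choose $x$ and $z$ for $R_{\mathfrak q}$ as in §2. Let
$$A=\prod_{\mathfrak p}(R/\mathfrak p)^+,$$
where $\mathfrak p$ runs over the minimal primes of $R$. Then $A$ is integral over $R$, and $\operatorname{Spec}A\to\operatorname{Spec}R$ is surjective. The ring $A_{\mathfrak q}$ is reduced and all its elements are squares, so it kills $z$.

The sequence $y$, the relations expressing $y_l\in\sqrt{\mathfrak qA_{\mathfrak q}}$, and the equation $\partial w=z$ involve only finitely many elements of $A_{\mathfrak q}$. Hence $S_{\mathfrak q}$ kills $z$ for some module-finite $R$-subalgebra $S\subseteq A$. The morphism $\operatorname{Spec}S\to\operatorname{Spec}R$ is a finite covering.

Suppose some $S$-module $U$ is faithfully flat over $R$. Then
$$\operatorname{Tor}_0^{R_{\mathfrak q}}(U_{\mathfrak q},\kappa(\mathfrak q))\ne0,\qquad\operatorname{Tor}_1^{R_{\mathfrak q}}(U_{\mathfrak q},\kappa(\mathfrak q))=0,$$
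contrary to Theorem 3.1. In particular, this finite covering is not an fpqc covering. ∎

## 5. Reflexive modules as summands of $R^+$

Until Corollary 5.4, $R$ is a semilocal Noetherian normal domain containing $\mathbb Q$, with fraction field $K$. We may assume $R\ne K$. The letter $\mathfrak p$ denotes a height-one prime and $v_{\mathfrak p}$ its valuation. For $\delta\in K[t]$, let $v_{\mathfrak p}(\delta)$ be the least valuation of a coefficient.

We first realize modules of rank one using double covers; compare [Ta, §4]. We then reduce to rank one using spectral covers, a device from the theory of vector bundles [BNR]. Both steps need the following lemma, in the spirit of Flenner's local Bertini theorems.

**Lemma 5.1.** *Let $\delta\in K[t]$ be nonzero with no repeated root. For all but finitely many $\lambda\in\mathbb Q$,*
$$v_{\mathfrak p}(\delta)\le v_{\mathfrak p}(\delta(\lambda))\le v_{\mathfrak p}(\delta)+1\quad\text{for every }\mathfrak p.$$

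*Proof.* After scaling, assume $\delta\in R[t]$. The first inequality is clear. For a fixed $\mathfrak p$, it is an equality for all but finitely many $\lambda$: divide $\delta$ by a power of a uniformizer and reduce modulo $\mathfrak p$. So it suffices to find a finite set of primes outside which $v_{\mathfrak p}(\delta(\lambda))\le1$ for every $\lambda\in\mathbb Q$ with $\delta(\lambda)\ne0$.

*Reduction to the complete case.* Let $\widehat R$ be the completion along the Jacobson radical. For each minimal prime $\mathfrak Q$ of $\widehat R$, the ring $\widehat R/\mathfrak Q$ is a complete local domain containing $R$. Let $B$ be its integral closure in a splitting field of $\delta$. By Cohen's structure theorem, $B$ is a normal domain finite over some $B_0=\kappa[[u_1,\dots,u_n]]$, where $\kappa$ is a field of characteristic zero.

Every $\mathfrak p$ is the contraction of a height-one prime $P$ of one of these finitely many rings $B$. Indeed, a minimal prime of $\mathfrak p\widehat R$ has height one and contracts to $\mathfrak p$, by flatness. Choose $\mathfrak Q$ inside it and apply lying over. The restriction of $v_P$ to $K$ is a positive integer multiple of $v_{\mathfrak p}$. So it suffices to find a finite exceptional set for each $B$.

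*Derivations.* The derivations $\partial/\partial u_a$ extend to $\operatorname{Frac}B$. We claim that an element $\tau$ killed by all of them is algebraic over $\kappa$. Differentiating the monic minimal polynomial of $\tau$ over $\operatorname{Frac}B_0$ shows that they kill its coefficients. Write a nonzero coefficient as $g/h$ in lowest terms in the factorial ring $B_0$. Then $g$ divides all its partial derivatives, and so does $h$. Comparing orders shows that $g$ and $h$ are units. Thus $g/h$ is a power series with zero partial derivatives and lies in $\kappa$. This proves the claim.

Write $\delta=\gamma\prod_l(t-\tau_l)$. For each $\tau_l$ transcendental over $\kappa$, choose one of these derivations, $d_l$, with $d_l\tau_l\ne0$. For all but finitely many height-one primes $P$ of $B$:

- all the $\tau_l$ lie in $B_P$;
- $\gamma$, the differences $\tau_l-\tau_{l'}$ for $l\neq l'$, and the elements $d_l\tau_l$ are units of $B_P$;
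- $d_l(B_P)\subseteq B_P$ for each chosen $d_l$.

The last condition holds because $B$ is finite over $B_0$.

Fix such a $P$ and a rational $\lambda$ with $\delta(\lambda)\ne0$. At most one factor $\lambda-\tau_l$ is a nonunit of $B_P$. For that factor, $\tau_l$ is transcendental over $\kappa$, since nonzero elements algebraic over $\kappa$ are units. The factor is not in $P^2B_P$, because $d_l(P^2B_P)\subseteq PB_P$ while $d_l(\lambda-\tau_l)$ is a unit. Hence $v_P(\delta(\lambda))\le1$. ∎

Let $\operatorname{tr}:\overline K\to K$ be the normalized trace, which averages over Galois conjugates. It restricts to an $R$-linear retraction $R^+\to R$, the Reynolds operator.

**Lemma 5.2.** *Every divisorial fractional ideal $I$ of $R$ is isomorphic to a direct summand of $R^+$.*

*Proof.* Write $I=\{f\in K:v_{\mathfrak p}(f)\ge n_{\mathfrak p}\text{ for all }\mathfrak p\}$, with almost all $n_{\mathfrak p}$ zero. The approximation theorem for Krull domains gives $a,b\in K^\times$ with
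$$\min\{v_{\mathfrak p}(a),v_{\mathfrak p}(b)\}=-2n_{\mathfrak p}\quad\text{for all }\mathfrak p.$$
By Lemma 5.1, some $g=a+\lambda b$ has $v_{\mathfrak p}(g)\in\{-2n_{\mathfrak p},\,-2n_{\mathfrak p}+1\}$ for all $\mathfrak p$.

Let $\theta^2=g$ in $\overline K$. For $f\in K$, the element $f\theta$ is integral over $R$ exactly when $f^2g\in R$, that is, when $f\in I$. So $K\theta\cap R^+=I\theta$.

Define $\rho(h)=\theta\operatorname{tr}(h/\theta)$. This is a $K$-linear projection of $\overline K$ onto $K\theta$. It is an average of elements $\pm\sigma(h)$, with $\sigma(h)$ conjugate to $h$, so it preserves $R^+$. It therefore retracts $R^+$ onto $I\theta$. ∎

For an endomorphism $\varphi$ of a finite-dimensional vector space, let $\Delta(\varphi)$ be the discriminant of its characteristic polynomial.

**Lemma 5.3.** *Let $N$ be a finitely generated reflexive $R$-module of rank $r\ge2$. There is $\varphi\in\operatorname{End}_R(N)$ with $v_{\mathfrak p}(\Delta(\varphi))\le1$ for every $\mathfrak p$.*

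*Proof.* We first check that the homogeneous polynomial $\Delta$ on $M_r(\overline K)$ is squarefree. Its zero set is irreducible, since it consists of the conjugates of upper triangular matrices whose first two diagonal entries agree. So $\Delta$ is, up to a scalar, a power of an irreducible polynomial. The exponent is one, because $\Delta$ has a simple zero at $t=0$ on the line
$$\begin{pmatrix}0&1\\t&0\end{pmatrix}\oplus\operatorname{diag}(1,2,\dots,r-2).$$

Let $\psi_1,\dots,\psi_h$ generate the $R$-module $\operatorname{End}_R(N)$. They span $M_r(K)$. Since each $N_{\mathfrak p}$ is free, they also span each $M_r(\kappa(\mathfrak p))$. All these fields contain $\mathbb Q$. So, given finitely many nonzero polynomials on these matrix spaces, there is a rational linear combination of the $\psi_l$ at which none of them vanishes.

Choose $\varphi_0\in\operatorname{End}_R(N)$ with $\Delta(\varphi_0)\ne0$. Let $\psi$ be a matrix of indeterminates. The polynomial $\Delta(t\varphi_0+\psi)\in\overline K[t,\psi]$ is squarefree, since it comes from $\Delta(\psi)$ by a change of variables. Its leading coefficient in $t$ is the constant $\Delta(\varphi_0)$. By Gauss's lemma, its discriminant with respect to $t$ is a nonzero polynomial in $\psi$.

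We can therefore choose $\varphi_1\in\operatorname{End}_R(N)$ such that:

- $\delta(t)=\Delta(t\varphi_0+\varphi_1)$ has no repeated root;
- $\Delta(\varphi_1)$ is a unit at each of the finitely many $\mathfrak p$ containing $\Delta(\varphi_0)$.

The coefficients of $\delta$ lie in every $R_{\mathfrak p}$ and include $\Delta(\varphi_0)$ and $\Delta(\varphi_1)$. So $v_{\mathfrak p}(\delta)=0$ for all $\mathfrak p$. By Lemma 5.1, $\varphi=\lambda\varphi_0+\varphi_1$ has the required property for some $\lambda\in\mathbb Q$. ∎

**Proof of Theorem D.** (1) Let $N$ be finitely generated and reflexive. By Lemma 5.2, we may assume its rank is at least two. Take $\varphi$ as in Lemma 5.3. Its characteristic polynomial $\chi$ is separable and has coefficients in $\bigcap R_{\mathfrak p}=R$. Put $S=R[Z]/(\chi)$. By Cayley–Hamilton, $N$ is an $S$-module with $Z$ acting as $\varphi$. Since $\chi$ is separable, $N\otimes_RK\cong S\otimes_RK$.

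The discriminant of $S_{\mathfrak p}$ over $R_{\mathfrak p}$ equals the discriminant of its normalization times the square of the determinant of the inclusion. It has valuation at most one, so that determinant is a unit and $S_{\mathfrak p}$ is normal. Since $S$ is $R$-free, $S=\bigcap S_{\mathfrak p}$ is normal.

Thus $S=S_1\times\dots\times S_n$, where each $S_l$ is a semilocal normal domain that is a finite extension of $R$. Correspondingly $N=\bigoplus N_l$, and we may identify $N_l$ with a fractional ideal of $S_l$. Reflexivity over $R$ gives
$$N_l=\bigcap_{\mathfrak p}(N_l)_{\mathfrak p}=\bigcap_{\mathfrak p}\ \bigcap_{P\cap R=\mathfrak p}(N_l)_P .$$
The primes $P$ of $S_l$ occurring here have height one, so $N_l$ is divisorial. By Lemma 5.2 applied to $S_l$, it is a direct summand of $S_l^+\cong R^+$. Hence $N$ is a direct summand of $(R^+)^n$.

(2) The ring $R^+$ is the directed union of the integral closures of $R$ in finite extensions of $K$. These are finitely generated reflexive $R$-modules. Together with (1), this shows that $\operatorname{Tor}^R_i(M,R^+)=0$ if and only if $\operatorname{Tor}_i^R(M,N)=0$ for all finitely generated reflexive $N$.

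Over a normal domain, these $N$ are exactly the second syzygies of finitely generated modules. So the condition says that $\operatorname{Tor}^R_{i+2}(M,C)=0$ for all finitely generated $C$. Equivalently, $M$ has flat dimension at most $i+1$. ∎

Bhatt, Iyengar and Ma showed that perfectoid algebras detect finite projective dimension [BIM, Theorem 4.1]. Here is a counterpart in equal characteristic zero, which does not assume normality.

**Corollary 5.4.** *Let $(R,\mathfrak m)$ be a Noetherian local domain containing $\mathbb Q$ whose normalization is finite, for example an excellent one. Let $M$ be a finitely generated $R$-module. If $\operatorname{Tor}_i^R(M,R^+)=\operatorname{Tor}_{i+1}^R(M,R^+)=0$ for some $i\ge1$, then $\operatorname{pd}_RM\le i+1$.*

*Proof.* Let $S$ be the normalization of $R$, and let $(P,\partial)$ be the minimal free resolution of $M$. Since $S$ is a direct summand of $S^+=R^+$, the complex $P\otimes_RS$ is exact in degrees $i$ and $i+1$.

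Put $C=\operatorname{coker}(\partial_i\otimes S)$. Then $\operatorname{Tor}_1^S(C,R^+)=H_i(P\otimes_RR^+)=0$, so $\operatorname{pd}_SC\le2$ by Theorem D. Hence $\operatorname{im}(\partial_{i+1}\otimes S)$ is projective, and $\operatorname{im}(\partial_{i+2}\otimes S)$ is a direct summand of $P_{i+1}\otimes_RS$. This summand lies in $\mathfrak m(P_{i+1}\otimes_RS)$, so it is zero by Nakayama's lemma. As $R\subseteq S$, we get $\partial_{i+2}=0$, and so $\operatorname{pd}_RM\le i+1$. ∎
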